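# An optimal bound on the query complexity for testing multiplicity codes

Claude

*Autonomous unpublished manuscript*

## Abstract

The multiplicity code of order $s$ and degree $d$ over $\mathbb F_q$ encodes an $n$-variate polynomial of degree at most $d$ by listing, at every point of $\mathbb F_q^n$, its derivatives of order less than $s$. Its relative distance is at least $\delta=1-d/(sq)$. These codes combine rate close to 1 with local correction, but their local testability has been much less well understood.

The known testers read an entire plane, and their proven rejection probability is $q^{-O(s)}$. This is too small to be useful at high rate, where $s$ grows with $n$. We give a tester that makes $k=O(q/\delta)$ queries and rejects words at distance $\rho$ from the code with probability $\Omega(\min\{1,k\rho\})$. The constants are absolute, and the only assumption is $\delta q\ge 10^4$. The rejection probability is optimal for $k$ queries. The number of queries is optimal for every constant $\delta\le 1/2$, and so is its dependence on $\delta$ when $s$ is large.

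As a consequence we obtain binary codes of length $N$, rate close to 1 and constant distance that are both locally testable and locally correctable with $\exp(O(\sqrt{\log N\log\log N}))$ queries. The best previous bound known to us is $N^{O(1/\log\log N)}$. Our starting point is the Reed-Muller test of Ron-Zewi and Sudan, which replaces a plane by a few concurrent lines inside it.

# 1 Introduction

This paper gives an optimal local test for multiplicity codes, and uses it to build high-rate codes that are locally testable and locally correctable at once. We define the codes first and then state the results.

Let $R=\mathbb F_q[x_1,\dots,x_n]$ with $n\ge2$, and let $R_{\le d}$ be the polynomials of total degree at most $d$. For $a\in\mathbb F_q^n$, let $I_a$ be the ideal of polynomials that vanish at $a$. A *word* $f$ assigns to each point $a$ a symbol $f_a\in R/I_a^s$. A polynomial $P$ defines the word $a\mapsto P \bmod I_a^s$, whose symbol at $a$ lists the Hasse derivatives of $P$ of order less than $s$. The *multiplicity code* $\mathrm{MULT}[n,d,s,q]$ of Kopparty, Saraf and Yekhanin [KSY14] consists of the words defined by $R_{\le d}$. Throughout, $\delta=1-d/(sq)$.

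## 1.1 Testing multiplicity codes

Write $\mathrm{dist}(f)$ for the least fraction of symbols that must be changed to turn $f$ into a codeword. A *tester* is a randomized algorithm that queries symbols of $f$, always accepts codewords, and rejects every other word with positive probability. We want few queries, and a rejection probability that is large in terms of $\mathrm{dist}(f)$.

For $s=1$ the code is a Reed-Muller code. When $d<q-q/p$, where $p$ is the characteristic, it can be tested on a random line [RS96, FS95]. In general, testers read a random subspace, and their optimal analysis is due to [BKSSZ10, HSS11]. Ron-Zewi and Sudan [RZS12] showed that over non-prime fields a sparse subset of the subspace suffices. Minzer and Zheng [MZ23] later gave an optimal analysis for tests of this kind, up to factors depending on $q$.

For $s>1$ the first tester was given by Karliner, Salama and Ta-Shma [KST22]. They showed that the line test fails once $d$ exceeds about $q$, and that the plane test works for $s<q$ (over prime fields, for all $d<sq-1$). Karliner and Ta-Shma [KT22] extended this over prime fields to higher degrees, using subspaces of higher dimension. These testers make at least $q^2$ queries, and the rejection probability guaranteed in both works has the form $q^{-O(s)}$.

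The standard high-rate parameters have $s\ge n^2$, so $q^s$ exceeds the block length $q^n$. Thus it remained open whether multiplicity codes can be tested efficiently in the regime for which they were designed. It was also open whether a whole plane must be read. Our main theorem answers both questions.

**Theorem 1.1** (Main). *Let $q$ be any prime power, and suppose $\delta q\ge10^4$. Then $\mathrm{MULT}[n,d,s,q]$ has a non-adaptive tester that makes $O(q/\delta)$ queries and rejects every word $f$ with probability at least*
$$\min\Big\{\frac1{800},\ \frac{q}{6\delta}\cdot\mathrm{dist}(f)\Big\}.$$
*The implied constant is absolute.*

The rejection probability cannot be improved by more than a constant factor. If each symbol of a codeword is corrupted independently with small probability $\rho$, then a $k$-query tester sees a corruption with probability at most $k\rho$. The number of queries is governed by the following bound.

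**Theorem 1.2.** *Suppose $\delta q\ge10^4$. Every tester for $\mathrm{MULT}[n,d,s,q]$ makes more than $(1-\delta)q$ queries. If also $\delta\le1/4$ and $s\ge q/\delta$, it makes more than $q/(24\delta)$ queries.*

So the query complexity is $\Theta(q)$ for every constant $\delta\le1/2$, and it is $\Theta(q/\delta)$ in the range of the second statement. We do not determine the dependence on $\delta$ for smaller $s$. We also say nothing about degrees above $s(q-10^4)$. A restriction of the same form, $\delta q\ge 6$, appears in the local corrector of [KSY14]. None of our constants is optimized.

## 1.2 Codes that are both testable and correctable

A code is *locally correctable* from a $\tau$ fraction of errors with $k$ queries if, given a word within distance $\tau$ of a codeword, any symbol of that codeword can be recovered with probability $2/3$ using $k$ queries.

Kopparty, Meir, Ron-Zewi and Saraf [KMRS17] used multiplicity codes to build high-rate locally correctable codes with $\exp(O(\sqrt{\log N\log\log N}))$ queries. To get testability in the same code they turned to lifted Reed-Solomon codes [GKS13], at a cost of $N^{O(1/\log\log N)}$ queries. Theorem 1.1 removes this cost.

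**Corollary 1.3.** *For every $\xi>0$ there are $\tau>0$ and an infinite family of binary linear codes of rate at least $1-\xi$ with the following properties. The code of length $N$ is locally correctable from a $\tau$ fraction of errors. It also has a tester that rejects words at distance $\rho$ with probability $\Omega(\rho)$. Both algorithms make $\exp(O(\sqrt{\log N\log\log N}))$ queries.*

## 1.3 Qualitative description and techniques

The key idea comes from [RZS12]. For $s=1$, $n=2$, $d=q-1$ and $q$ even, their test takes the inner product of $f$ with $((x+y)^{q-1}-x^{q-1})/y$. This polynomial is supported on three concurrent lines, and the test says that
$$\sum_{t\ne0}\frac{f(t,0)+f(0,t)+f(t,t)}{t}=0 .$$
Each line contributes the derivative of $f$ at the origin in its own direction. The word does not list these derivatives, but the lines determine them, and the test checks that they fit together.

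We use the same principle at order $s$. A line determines the polynomial along it, together with about $\delta s$ derivatives normal to it. Hence $O(1/\delta)$ coplanar lines through a point overdetermine the derivatives of order $s$ there, which are the first ones missing from the word. We call such a set of lines a *star*.

A second obstruction arises when $s>1$. As observed in [KST22], the polynomial $x^qy-xy^q$ has degree $q+1$, but has degree at most $q$ on every line. To catch it and its powers we move the center of the star to infinity, so that the lines become parallel. We call this a *strip*. Our tester checks random lines, stars and strips.

The usual self-correction analysis [KS08] composes two constraints, and here that would need derivatives of order up to $2s-2$. We instead build the nearby polynomial directly. In a plane, we glue the polynomials found on a grid of lines into one polynomial of slightly excessive degree. Stars show that it is right on most other lines, and strips then show that its degree is at most $d$. To pass from planes to the whole space we use induction on the dimension, following the scheme of [BKSSZ10, HSS11]. The new point in the induction is that hyperplanes are glued together with their normal derivatives, which avoids any loss in $s$.

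**Organization.** Section 2 fixes notation, defines the tests and restates Theorem 1.1. Section 3 analyzes the tests in a plane and proves Theorem 1.2. Section 4 treats higher dimensions, and Section 5 proves Corollary 1.3.

# 2 Background and restatement of problem

Through Section 4 we fix a word $f$ and assume $\delta q\ge10^4$. Put $\mathbb F=\mathbb F_q$ and
$$\theta=\delta s,\qquad b=\lfloor\theta/100\rfloor+1,\qquad L=\lceil 8s/b\rceil .$$
We will often use the relations
$$d=(s-\theta)q,\qquad b\le s,\qquad b-1\le\theta/100,\qquad s/b\le100/\delta\le q/100. \tag{1}$$

## 2.1 Flats and normal derivatives

A *flat* is an affine subspace of $\mathbb F^n$. For a flat $V$, let $I_V$ be the ideal generated by the polynomials of degree at most 1 that vanish on $V$. Choose affine coordinates $(x,w)$ with $V=\{w=0\}$, and expand $P=\sum_\alpha w^\alpha P_\alpha(x)$. We call $P_\alpha$ a *normal derivative* of $P$ along $V$. Its degree is at most $\deg P-|\alpha|$.

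For $a\in V$, let $\mathfrak m_a\subset\mathbb F[x]$ be the ideal of $a$. For real $t\ge0$,
$$P\in I_a^s+I_V^{\lfloor t\rfloor+1}\iff P_\alpha\in\mathfrak m_a^{s-|\alpha|}\ \text{ for all }|\alpha|\le t. \tag{2}$$
Let $\mathrm{err}_{V,t}(P)$ be the fraction of points $a\in V$ at which $f_a-P$ fails (2). For $V=\mathbb F^n$ this is the distance between $f$ and the word of $P$.

**Fact 2.1** ([DKSS13]). *If $g$ is a nonzero polynomial in $k\ge1$ variables, its average order of vanishing over $\mathbb F^k$ is at most $\deg(g)/q$.*

**Lemma 2.2.** *If $\deg g\le d$, and $g$ vanishes to order at least $s-\theta/2$ at more than a $1-\delta/2$ fraction of $\mathbb F^k$, then $g=0$.*

*Proof.* The average order exceeds $s(1-\delta/2)^2>d/q$. ∎

**Lemma 2.3.** *Let $h_1,h_2,\dots$ define distinct hyperplanes through $a$. If $g\in\mathfrak m_a^e+(h_i^{\beta_i})$ for every $i$, then $g$ vanishes at $a$ to order at least $\min\{e,\sum_i\beta_i\}$.*

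*Proof.* Take $a$ as the origin. Each homogeneous part of $g$ of degree less than $e$ is divisible by every $h_i^{\beta_i}$, and hence by their product. ∎

The next lemma turns agreement on many hyperplanes into agreement at most points.

**Lemma 2.4.** *Let $h_1,\dots,h_K$ define distinct hyperplanes $H_1,\dots,H_K$ of a flat $V$, and let $\beta\ge4sq/K$ be an integer. Suppose that for each $i$, all but a $\rho$ fraction of the points $a\in H_i$ satisfy*
$$(f_a-P)_\alpha\in\mathfrak m_a^{s-|\alpha|}+(h_i^\beta)\quad\text{for all }|\alpha|\le t .$$
*Then $\mathrm{err}_{V,t}(P)\le4q/K+4\rho$.*

*Proof.* Let $a\in V$ be uniform and put $\mu=K/q$. The number of $H_i$ through $a$ has mean $\mu$ and variance at most $\mu$. So it is below $\mu/2$ with probability at most $4/\mu$. The number of $H_i$ through $a$ for which the displayed condition fails has mean at most $\rho\mu$. So it exceeds $\mu/4$ with probability at most $4\rho$. Outside these two events the condition holds for at least $\mu/4\ge s/\beta$ hyperplanes through $a$, and Lemma 2.3 gives (2). ∎

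## 2.2 Lines, stars and strips

A set $X\subseteq\mathbb F^n$ is *consistent* if some $P\in R_{\le d}$ satisfies $P\equiv f_a\pmod{I_a^s}$ for all $a\in X$. Such a $P$ is a *witness* for $X$.

**Definition 2.5.** Let $V$ be a flat of dimension at least 2. Each of the following tests picks a set $X\subseteq V$, queries it, and accepts if and only if $X$ is consistent. All choices are uniform.

- *Line test:* $X$ is a line.
- *Star test:* pick a plane and a point in it. Then $X$ is the union of $L$ distinct lines of the plane through that point.
- *Strip test:* pick a plane and a direction in it. Then $X$ is the union of $L$ distinct lines of the plane in that direction.

The tests are well defined because $L\le q$. Denote their rejection probabilities by $\mathrm{line}(V)$, $\mathrm{star}(V)$ and $\mathrm{strip}(V)$, and set
$$\Phi(V)=\frac{\mathrm{line}(V)}{\delta}+\frac{\mathrm{star}(V)+\mathrm{strip}(V)}{\min\{1,\theta\}} .$$
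By symmetry, if $\dim V\ge3$ then $\Phi(V)$ is the average of $\Phi(H)$ over the hyperplanes $H$ of $V$.

**Theorem 2.6.** *If $\Phi(\mathbb F^n)\le1/400$, then $\mathrm{dist}(f)\le3\,\mathrm{line}(\mathbb F^n)/q$.*

*Proof of Theorem 1.1 from Theorem 2.6.* Run the line test $\lceil1/\delta\rceil$ times and each of the other two tests $\lceil1/\theta\rceil$ times, independently. Accept if all runs accept. Codewords are always accepted.

If $\theta\ge1$ then $L=O(1/\delta)$ by (1). If $\theta<1$ then $L=8s$, and $L\lceil1/\theta\rceil\le16/\delta$. In both cases the total number of queries is $O(q/\delta)$.

The rejection probabilities of the runs sum to at least $\Phi=\Phi(\mathbb F^n)$. So the tester rejects with probability at least $1-e^{-\Phi}\ge\frac12\min\{1,\Phi\}$. Either $\Phi>1/400$, or Theorem 2.6 gives $\Phi\ge q\cdot\mathrm{dist}(f)/(3\delta)$. ∎

# 3 Pencils of lines and the new test

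The core of the argument is the case of a plane.

**Lemma 3.1** (Main technical lemma). *Let $\Pi$ be a plane with $\Phi(\Pi)\le1/200$. Then some $G\in R_{\le d}$ has $\mathrm{err}_{\Pi,\theta/4}(G)\le\delta/100$.*

We begin with a gluing lemma, which is used again in Section 4. It is a Chinese remainder theorem in the spirit of Noether's classical $AF+BG$ theorem.

## 3.1 Gluing along pencils

A set of hyperplanes is a *pencil* if their equations span a space of dimension at most 2. Equivalently, they are all parallel or they all contain a common flat of codimension 2.

**Lemma 3.2.** *Let $h_1,\dots,h_K$ define distinct hyperplanes of $\mathbb F^k$, let $\beta_i\ge1$, and let $p_i$ be polynomials of degree at most $D$. Consider the congruences $g\equiv p_i\pmod{h_i^{\beta_i}}$. Suppose that the congruences belonging to any one pencil have a common solution of degree at most $D$. Then all $K$ congruences have a common solution of degree at most $D$.*

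*Proof.* Homogenize each $h_i$ to a linear form, and all other polynomials to forms of degree $D$. This preserves the congruences. We use induction on $K$, the case $K=1$ being trivial. Let $g'$ solve the first $K-1$ congruences.

Partition $\{1,\dots,K-1\}$ into classes according to the span of $h_i$ and $h_K$. For a class $J$, put $\pi_J=\prod_{i\in J}h_i^{\beta_i}$. The set $J\cup\{K\}$ is a pencil, so its congruences have a solution $g_J$. Then $\pi_J$ divides $g'-g_J$, and therefore
$$p_K-g'\in\mathfrak a_J:=(h_K^{\beta_K},\pi_J).$$

The ideal $\mathfrak a_J$ is generated by polynomials in two linear forms that span the pencil. An $h_i$ from another class lies outside this span. It can be taken as a third variable, so it is not a zero divisor modulo $\mathfrak a_J$.

Now take the classes one at a time. Suppose $p_K-g'\equiv A\pi\pmod{h_K^{\beta_K}}$, where $\pi$ is the product of the $\pi_{J'}$ already treated. For a new class $J$ we have $A\pi\in\mathfrak a_J$, and hence $A\in\mathfrak a_J$. So we may replace $\pi$ by $\pi\pi_J$. At the end,
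$$p_K-g'\equiv A\prod_{i<K}h_i^{\beta_i}\pmod{h_K^{\beta_K}},$$
and $A$ may be taken homogeneous of the appropriate degree (or zero). The form $g'+A\prod_{i<K}h_i^{\beta_i}$ solves all $K$ congruences. ∎

## 3.2 The test in a plane

Fix $\Pi=\{w=0\}$ as in Lemma 3.1. All lines in this subsection lie in $\Pi$, and $h_\ell\in\mathbb F[x_1,x_2]$ is an equation of the line $\ell$. Call a line *good* if it is consistent, and fix a witness $P_\ell$ for each good line.

Let $Q$ be a witness for any set that contains $\ell$. Then $Q-P_\ell\in I_a^s$ for all $a\in\ell$. By Lemma 2.2, the normal derivatives of $Q-P_\ell$ along $\ell$ of order at most $\theta/2$ are zero. In particular,
$$Q_\alpha\equiv(P_\ell)_\alpha\pmod{h_\ell^b}\qquad\text{for all }|\alpha|\le\theta/4. \tag{3}$$

**Choosing a grid.** Let $r=\lceil(s+1)/b\rceil$. By (1) we have $rb\le2s$, $r+1\le L$ and $r\le q/50$. Pick distinct directions $u_1,\dots,u_r$ at random, and call the lines in these directions *grid lines*. Let $B$ be the number of grid lines that are not good.

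For a non-grid line $\ell$ and $a\in\ell$, let $S(a,\ell)$ be the union of $\ell$ and the $r$ grid lines through $a$. Let $\epsilon_\ell$ be the fraction of $a\in\ell$ for which $S(a,\ell)$ is inconsistent. Let $\epsilon$ be the average of $\epsilon_\ell$ over the non-grid lines.

We have $\mathbb E[B]=rq\cdot\mathrm{line}(\Pi)\le rq\delta/200$. Subsets of consistent sets are consistent, so $\mathbb E[\epsilon]\le\mathrm{star}(\Pi)\le\theta/200$. By Markov's inequality we can fix the directions so that $B$ and $\epsilon$ are at most three times these bounds. Then
$$bB\le\theta q/4,\qquad\epsilon\le3\theta/200. \tag{4}$$

Let $\mathcal L$ be the set of good non-grid lines with $\epsilon_\ell\le\theta/4$. The fraction of lines of $\Pi$ outside $\mathcal L$ is at most $\frac1{50}+\frac1{200}+\frac{12}{200}<\frac1{10}$. Note that $\mathcal L$ does not depend on any normal derivative.

Now fix $\alpha$ with $|\alpha|\le\theta/4$. Write $\sigma=s-|\alpha|$ and $p_\ell=(P_\ell)_\alpha$. If two good lines $\ell,\ell'$ pass through $a$, both witnesses agree with $f_a$, and so
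$$p_\ell\equiv p_{\ell'}\pmod{\mathfrak m_a^\sigma}. \tag{5}$$
Choose $\beta_1,\dots,\beta_r\in\{0,\dots,b\}$ with $\sum_i\beta_i=\sigma+1$. The next three lemmas construct a polynomial from the grid, extend its agreement to $\mathcal L$, and bound its degree.

**Lemma 3.3.** *There is a polynomial $g\in\mathbb F[x_1,x_2]$ of degree at most $d+qb$ such that $g\equiv p_\ell\pmod{h_\ell^{\beta_i}}$ for every $i$ and every good line $\ell$ in direction $u_i$.*

*Proof.* Ignore the directions with $\beta_i=0$. By Lemma 3.2, it suffices to solve the congruences on each pencil.

Suppose the pencil consists of parallel lines $y=c$ in direction $u_i$. The Chinese remainder theorem gives polynomials $e_c(y)$ of degree less than $qb$ that are $1$ modulo $(y-c)^{\beta_i}$ and $0$ modulo the other moduli. Then $\sum_c e_c\,p_{\{y=c\}}$ is a solution.

Suppose the pencil consists of lines through a point $a$. Take $a$ as the origin, and solve separately in each degree $e\le d$. If $e<\sigma$, the degree-$e$ parts of all the $p_\ell$ coincide by (5). Now let $e\ge\sigma$. The exponents of the lines in the pencil have some sum $m\le\sigma+1\le e+1$. Reducing binary forms of degree $e$ modulo these powers is a linear map from a space of dimension $e+1$ to a space of dimension $m$. Its kernel consists of the multiples of their product, and has dimension $e+1-m$. So the map is onto. ∎

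**Lemma 3.4** (Stars). *For every $\ell\in\mathcal L$ we have $g\equiv p_\ell\pmod{h_\ell^b}$.*

*Proof.* For $a\in\ell$, let $\mu(a)$ be the sum of $\beta_i$ over those $i$ for which the line through $a$ in direction $u_i$ is good. Each grid line meets $\ell$ exactly once, so
$$\sum_{a\in\ell}\mu(a)\ge(\sigma+1)q-bB .$$

By (5), Lemma 3.3 and Lemma 2.3, the difference $g-p_\ell$ vanishes at $a$ to order at least $\min\{\sigma,\mu(a)\}\ge\mu(a)-1$.

A consistent star gains one more order. Suppose $S(a,\ell)$ has a witness $Q$. Then all its lines are good, so $\mu(a)=\sigma+1$. By (3) and Lemma 3.3, the difference $g-Q_\alpha$ is divisible by a product of $\sigma+1$ linear polynomials that vanish at $a$. Applying (3) to $\ell$ as well gives
$$g-p_\ell\in\mathfrak m_a^{\mu(a)}+(h_\ell^b).$$

Take $h_\ell$ as a coordinate. For $j<b$, let $c_j$ be the coefficient of $h_\ell^j$ in $g-p_\ell$; it is a univariate polynomial on $\ell$. By the two cases above, together with (1) and (4), its orders of vanishing at the points of $\ell$ sum to at least
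$$(\sigma+1)q-bB-\epsilon_\ell q-jq\ \ge\ (s+1-0.76\,\theta)\,q .$$
Its degree is at most $d+qb\le(s+1-0.99\,\theta)q$. Hence $c_j=0$. ∎

**Lemma 3.5** (Strips). *The polynomial $g$ has degree at most $d-|\alpha|$.*

*Proof.* A random strip has more than $L/2$ lines outside $\mathcal L$ with probability at most $1/5$. It is inconsistent with probability at most $1/200$. So at least half of the $q+1$ directions have a consistent strip with at least $L/2$ lines in $\mathcal L$.

Suppose $\deg g>d-|\alpha|$, and let $\bar g\neq 0$ be the top homogeneous part of $g$. Take one of these strips, with witness $Q$. By (3) and Lemma 3.4, the difference $g-Q_\alpha$ is divisible by $h_\ell^b$ for at least $L/2$ parallel lines $\ell$. Its top homogeneous part is $\bar g$, because $\deg Q_\alpha\le d-|\alpha|$. So the linear form of this direction divides $\bar g$ at least $bL/2\ge4s$ times.

Summing over the directions gives $\deg g\ge2s(q+1)>d+qb$. This contradicts Lemma 3.3. ∎

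*Proof of Lemma 3.1.* For each $|\alpha|\le\theta/4$, let $G_\alpha$ be the polynomial $g$ constructed above. Put $G=\sum_\alpha w^\alpha G_\alpha$. By Lemma 3.5, $G\in R_{\le d}$. By Lemma 3.4, every $\ell\in\mathcal L$ and every $a\in\ell$ satisfy
$$(f_a-G)_\alpha\in\mathfrak m_a^{s-|\alpha|}+(h_\ell^b)\quad\text{for all }|\alpha|\le\theta/4 .$$
We have $|\mathcal L|\ge0.9q^2$, and so $b\ge4sq/|\mathcal L|$ by (1). Lemma 2.4, with $\rho=0$, gives $\mathrm{err}_{\Pi,\theta/4}(G)\le5/q\le\delta/100$. ∎

## 3.3 Tightness of our analysis

*Proof of Theorem 1.2.* Let $F$ be a form of degree $d+1$. Since $d+1<sq$, Fact 2.1 shows that its word is not a codeword. So some run of the tester rejects it, after querying a set $X$.

Suppose there is a polynomial $G$ whose top homogeneous part is $F$ and which vanishes to order $s$ on $X$. Then the codeword $F-G$ agrees with $F$ on $X$ and is rejected by the same run, which is impossible. It therefore suffices to fix $F$ and find such a $G$ for every small set $X$. Write $k=|X|$; we may assume $k\ge1$.

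For the first bound take $F=x_1^{d+1}$. If $k\le(1-\delta)q=d/s$, take
$$G=x_1^{d+1-sk}\prod_{c\in X}(x_1-c_1)^s .$$

For the second bound let $\Delta=x_1^qx_2-x_1x_2^q$ and $\Delta_c=\Delta(x_1-c_1,x_2-c_2)$. The polynomial $\Delta_c$ has top part $\Delta$. It vanishes on all of $\mathbb F^n$, and it vanishes to order $q+1$ at $c$. Put
$$e=\Big\lfloor\frac{d+1}{q+1}\Big\rfloor,\qquad F=x_1^{d+1-e(q+1)}\Delta^e .$$
Our assumptions give $s-e\le\theta+s/q+1\le3\theta$, and hence $e\ge s/4$.

Suppose $k\le q/(24\delta)$. Then $k\le e$, so $m=\lfloor e/k\rfloor$ satisfies $m\ge s/(8k)\ge3\theta/q$. The polynomial
$$G=x_1^{d+1-e(q+1)}\,\Delta^{e-mk}\prod_{c\in X}\Delta_c^m$$
has top part $F$. At each point of $X$ it vanishes to order at least $e+qm\ge s$. ∎

# 4 Proof of Theorem 2.6

The proof has two steps. Section 4.1 shows that a polynomial that is moderately close to $f$ must be very close when the line test rarely rejects. Section 4.2 uses this to climb from planes to $\mathbb F^n$ without accumulating error.

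## 4.1 Rejecting words that are close to the code

**Lemma 4.1.** *Let $V$ be a flat of dimension at least 2, let $t\le\theta/4$, and let $P\in R_{\le d}$. If $\rho=\mathrm{err}_{V,t}(P)\le\delta/100$, then $\mathrm{line}(V)\ge\frac13\min\{1,q\rho\}$.*

*Proof.* Assume $\rho>0$, and let $E\subseteq V$ be the set of points counted by $\rho$. For $a\in E$, fix $\alpha$ with $|\alpha|\le t$ and $(f_a-P)_\alpha\notin\mathfrak m_a^{s-|\alpha|}$. Let $\phi_a$ be the lowest nonzero homogeneous part of $(f_a-P)_\alpha$, expanded around $a$. Its degree is less than $s-|\alpha|$.

For a line $\ell\subseteq V$, let $J_\ell\subset\mathbb F[x]$ be the ideal generated by its linear equations within $V$. Say that a line $\ell$ through $a$ *sees* $a$ if $\phi_a\notin J_\ell^b$. If $\ell$ does not see $a$, then $\phi_a$ vanishes to order $b$ at every point of $\ell$. By Fact 2.1 and (1), this happens for at most a fraction $2s/(bq)\le1/50$ of the lines of $V$ through $a$.

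We claim that a line $\ell$ is inconsistent if it sees a point of $E$ and $|E\cap\ell|<\delta q/2$. Suppose it had a witness $Q$. For $|\alpha|\le t$, the polynomial $(Q-P)_\alpha$ vanishes to order $s-|\alpha|$ on $\ell\setminus E$. Its normal derivatives along $\ell$ of order less than $b$ then vanish to order at least $s-\theta/2$ on $\ell\setminus E$. By Lemma 2.2 they are zero, so $(Q-P)_\alpha\in J_\ell^b$. For $a\in E\cap\ell$ we conclude that
$$(f_a-P)_\alpha\in\mathfrak m_a^{s-|\alpha|}+J_\ell^b .$$
Both ideals are homogeneous around $a$, so $\phi_a\in J_\ell^b$. This proves the claim.

Now let $\ell$ be random, and put $Y=|E\cap\ell|$ and $\lambda=q\rho$. Then $\mathbb E[Y]=\lambda$ and $\mathbb E[Y(Y-1)]\le\lambda^2$. Let $Z$ be the number of points of $E$ seen by $\ell$ if $Y<\delta q/2$, and let $Z=0$ otherwise. Since $\lambda\le\delta q/100$,
$$\mathbb E[Z]\ge0.98\lambda-\frac{\lambda^2}{\delta q/2-1}\ge0.94\lambda,\qquad\mathbb E[Z^2]\le\lambda+\lambda^2 .$$
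By the claim and the Cauchy-Schwarz inequality,
$$\mathrm{line}(V)\ge\Pr[Z>0]\ge\frac{0.88\lambda}{1+\lambda}\ge\frac13\min\{1,\lambda\}.\qquad∎$$

## 4.2 From planes to the whole space

We will glue hyperplanes that are in general position, so that only pairs need to be checked.

**Lemma 4.2.** *Let $k\ge3$, and let $\mathcal H$ contain at least a $\gamma$ fraction of the hyperplanes of $\mathbb F^k$. Then $\mathcal H$ contains $\lceil\gamma\,2^{k-3}q^2\rceil$ hyperplanes such that no two are parallel and no three form a pencil.*

*Proof.* A *cap* is a set of vectors any three of which are linearly independent. An elliptic quadric gives a cap of size $q^2+1$ in $\mathbb F^4$. If $C$ is a cap then so is $C\times\{0,1\}$. Hence the $(k+1)$-dimensional space of polynomials of degree at most 1 contains a cap of size $2^{k-3}(q^2+1)$.

After a linear change of basis, one member of the cap is the constant $1$. The others define at least $2^{k-3}q^2$ hyperplanes, no two parallel and no three in a pencil. A random invertible affine map preserves these properties and sends each hyperplane to a uniformly random one. So some image of the family has at least a $\gamma$ fraction of its members in $\mathcal H$. ∎

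For $k\ge3$ define
$$\gamma_k=\tfrac18\,2^{-(k-3)/2},\qquad K_k=\lceil\gamma_k2^{k-3}q^2\rceil,\qquad\beta_k=\lceil4sq/K_k\rceil .$$
Starting from $c_2=1/200$ and $t_2=\theta/4$, put
$$c_k=(1-\gamma_k)c_{k-1},\qquad t_k=t_{k-1}-(\beta_k-1).$$
We have $\sum_k\gamma_k\le1/2$, and
$$\sum_k(\beta_k-1)\le110\,s/q\le0.011\,\theta .$$
Hence $c_k\ge1/400$ and $0\le t_k\le\theta/4$ for all $k$.

**Proposition 4.3.** *Let $V$ be a flat of dimension $k\ge2$ with $\Phi(V)\le c_k$. Then some $P\in R_{\le d}$ has $\mathrm{err}_{V,t_k}(P)\le3\,\mathrm{line}(V)/q$.*

*Proof.* Since $\mathrm{line}(V)<1/3$, Lemma 4.1 shows that it is enough to find $P\in R_{\le d}$ with $\mathrm{err}_{V,t_k}(P)\le\delta/100$. For $k=2$ this is Lemma 3.1. Let $k\ge3$, and write $K=K_k$ and $\beta=\beta_k$.

By averaging, at least a $\gamma_k$ fraction of the hyperplanes $H$ of $V$ have $\Phi(H)\le c_{k-1}$. Choose $H_1,\dots,H_K$ among them as in Lemma 4.2, with equations $h_1,\dots,h_K$. By induction there are $P_i\in R_{\le d}$ with
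$$\mathrm{err}_{H_i,t_{k-1}}(P_i)\le\rho:=\frac{3\delta}{200q}.$$

We first compare two of these polynomials. For $i\ne j$, the flat $Z=H_i\cap H_j$ has dimension $k-2\ge1$, and it contains a $1/q$ fraction of each hyperplane. So at most a fraction $2q\rho<\delta/2$ of $Z$ consists of points where $P_i$ or $P_j$ errs.

Use coordinates $w$ normal to $V$, together with $h_i$, $h_j$ and coordinates on $Z$. Consider the coefficient of $w^\alpha h_i^eh_j^{e'}$ in $P_i-P_j$, where $|\alpha|\le t_k$ and $e,e'<\beta$. It is a polynomial on $Z$ of degree at most $d$. Both $|\alpha|+e$ and $|\alpha|+e'$ are at most $t_{k-1}$. So, by (2), at each point of $Z$ where neither polynomial errs, this coefficient vanishes to order at least
$$s-|\alpha|-e-e'\ge s-\theta/2 .$$
By Lemma 2.2 it is zero. Therefore
$$(P_i)_\alpha-(P_j)_\alpha=Ah_i^\beta+A'h_j^\beta ,$$
where both terms on the right have degree at most $d-|\alpha|$. The polynomial $(P_i)_\alpha-Ah_i^\beta$ is congruent to $(P_i)_\alpha$ modulo $h_i^\beta$ and to $(P_j)_\alpha$ modulo $h_j^\beta$.

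Every pencil among the $H_i$ has at most two members. So Lemma 3.2 gives, for each $|\alpha|\le t_k$, a polynomial $P_\alpha$ of degree at most $d-|\alpha|$ with
$$P_\alpha\equiv(P_i)_\alpha\pmod{h_i^\beta}\quad\text{for all }i .$$
Put $P=\sum_{|\alpha|\le t_k}w^\alpha P_\alpha\in R_{\le d}$.

Let $a\in H_i$ be a point where $P_i$ does not err. Since $t_k+\beta-1=t_{k-1}$, we have
$$(f_a-P)_\alpha\in\mathfrak m_a^{s-|\alpha|}+(h_i^\beta)\quad\text{for all }|\alpha|\le t_k .$$
Lemma 2.4 and the bound $K\ge q^2/8$ now give $\mathrm{err}_{V,t_k}(P)\le32/q+4\rho\le\delta/100$. ∎

*Proof of Theorem 2.6.* Apply Proposition 4.3 to $V=\mathbb F^n$, using $c_n\ge1/400$. ∎

# 5 Proof of Corollary 1.3

We use the following result of [KSY14]. If $q\ge\max\{10n,\,(d+6s)/s,\,12(s+1)\}$, then $\mathrm{MULT}[n,d,s,q]$ is locally correctable from a $\delta/10$ fraction of errors with $O(s)^n\cdot q$ queries. The rest is the distance amplification of Alon, Edmonds and Luby [AEL95], applied as in [KMRS17]. We give the details in order to check both properties on the same code. Assume $\xi<1$.

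**The outer code.** For large $n$ take
$$s=n^3,\qquad q=2^{\lceil n\log_2n\rceil},\qquad d=(n^3-n)q,$$
so that $\delta=n^{-2}$. The rate is
$$\frac{\binom{d+n}{n}}{q^n\binom{s+n-1}{n}}\ge\Big(\frac{d}{q(s+n)}\Big)^n\ge1-\frac2n .$$
Write each symbol as a string of $m=n^{O(n)}$ bits. This gives a binary linear code $W$ of length $M$, with $\log M=\Theta(n^2\log n)$. It is locally correctable from a fraction $\tau_0=\delta/(10m)$ of errors with $n^{O(n)}$ queries. By Theorem 1.1, it has a tester with $n^{O(n)}$ queries that rejects words at distance $\rho$ with probability $\Omega(\rho)$.

**Amplification.** By the Gilbert-Varshamov bound, there is $\gamma=\gamma(\xi)>0$ such that systematic binary linear codes of rate at least $1-\xi/4$ and relative distance at least $\gamma$ exist at all large lengths. Put $D=\lceil32/(\gamma\tau_0)\rceil=n^{O(n)}$.

Split a string $x\in\mathbb F_2^M$ into $v$ blocks, padding the last with zeros, and encode each block by such a code of length $D$. Take a $D$-regular bipartite multigraph with $v$ vertices on each side and second singular value at most $2\sqrt D$; these exist for all $v$ [MSS18]. Write the $i$th encoded block on the edges at the $i$th left vertex. Finally, encode the $D$ bits at each right vertex by another such code, of length at most $2D$.

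Call the result $E(x)\in\mathbb F_2^N$. The map $E$ is linear and systematic. Each output bit depends on at most $D^2$ input bits, and each input bit affects at most $2D^2$ output bits. The code $E(W)$ has rate at least $1-\xi$ for large $n$. Also $n^{O(n)}=\exp(O(\sqrt{\log N\log\log N}))$, so it suffices to correct and test $E(W)$ with $n^{O(n)}$ queries.

**Correction.** Suppose $y$ is within distance $\tau=\gamma^2/8$ of $E(x)$, where $x\in W$. Decode each right block to the nearest codeword, and then each left block. At most $\gamma v/4$ right blocks are decoded wrongly. By the expander mixing lemma, at most $16v/(\gamma D)\le\tau_0v/2$ left vertices have $\gamma D/2$ or more edges to those blocks. All other left blocks are decoded correctly.

We thus have access, at $2D^2$ queries per bit, to a string within distance $\tau_0$ of $x$. To correct one bit of $E(x)$, use the corrector of $W$ to recover the at most $D^2$ bits of $x$ on which it depends, repeating $O(\log D)$ times for each.

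**Testing.** Given $y$, let $x$ be its systematic part. Run the tester of $W$ on $x$, and compare $y$ with $E(x)$ at a random position. Writing $\mathrm{dist}(\cdot,\cdot)$ for relative Hamming distance,
$$\mathrm{dist}(y,E(W))\le\mathrm{dist}(y,E(x))+2D^2\,\mathrm{dist}(x,W).$$
So one round rejects with probability $\Omega(\mathrm{dist}(y,E(W))/D^2)$. Running $D^2$ independent rounds gives the required tester. ∎
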